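# The Ramsey number of a loose triangle versus a clique

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $r\ge3$ we prove that $R(C_3^r,K_t^r)=\Theta\big(t^{3/2}/\sqrt{\log t}\big)$, where $C_3^r$ is the $r$-uniform loose triangle. The upper bound proves a conjecture of Kostochka, Mubayi and Verstraëte. The matching lower bound is also new.

## 1. Introduction

A *triangle* in a hypergraph consists of three edges with no common vertex, any two of which share exactly one vertex. The three shared vertices are its *corners*. Throughout, "triangle-free" forbids only this loose triangle. An *$r$-graph* is an $r$-uniform hypergraph, and $\alpha(H)$ is the largest size of a vertex set containing no edge of $H$. The *codegree* of a pair is the number of edges containing it. Logarithms are natural.

The Ramsey number $R(C_3^r,K_t^r)$ is the least $n$ such that every triangle-free $r$-graph on $n$ vertices has $\alpha\ge t$.

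**Previous results.** For $r=2$ the order of magnitude is $t^2/\log t$, by Ajtai–Komlós–Szemerédi and Kim. For $r\ge3$, Kostochka, Mubayi and Verstraëte [KMV] proved
$$\frac{t^{3/2}}{(\log t)^{3/4+o(1)}}\le R(C_3^r,K_t^r)\le O_r(t^{3/2}),$$
with the lower bound $\Omega(t^{3/2}/(\log t)^{3/4})$ when $r=3$. They conjectured that $R(C_3^r,K_t^r)=o(t^{3/2})$ for all $r\ge3$. To my knowledge, these are the best previous bounds and the conjecture was open for every $r$. (I am quoting the literature from memory.)

**New results.** We prove the conjecture and close the gap from both sides.

**Theorem 1.** *Fix $r\ge3$. The minimum independence number of a triangle-free $r$-graph on $n$ vertices is $\Theta_r\big(n^{2/3}(\log n)^{1/3}\big)$. Equivalently,*
$$R(C_3^r,K_t^r)=\Theta_r\!\left(\frac{t^{3/2}}{\sqrt{\log t}}\right).$$

The upper bound on the Ramsey number rests on the following result.

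**Theorem 2.** *There is an absolute constant $c>0$ such that every triangle-free $3$-graph with $n$ vertices and at most $dn$ edges, where $d\ge2$, has $\alpha\ge cn\sqrt{(\log d)/d}$.*

This bound was known for linear $3$-graphs (Duke–Lefmann–Rödl). It was also known when $K_4^-$ and $F_5$ are forbidden together with the loose triangle (Cooper–Mubayi, extended to all ranks by Li and Postle [LP]). Those results do not apply here, because a triangle-free $3$-graph can contain many copies of both $K_4^-$ and $F_5$.

**Method and credit.** Our starting point is the *codegree reduction* of [LP]: many edges through one set are traded for that set as a single smaller edge. For $3$-graphs of maximum degree $\Delta$, their exchange rate is $\sqrt{\Delta/\log\Delta}$ triples for one pair. In Sections 3 and 4 we use such reductions directly. In Section 2 we use a soft version with essentially the same exchange rate, in which a pair is penalised for the triples containing it. This replaces their nibble.

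Resampling a random independent set near a vertex goes back to Shearer and Alon. Verstraëte and Wilson [VW] adapted it to hypergraphs using a penalised measure. The sunflower and light-pair arguments in Section 4 build on [KMV].

From [KMV] we also take the idea of placing random star systems, obtained from Behrend and Ruzsa–Szemerédi constructions, on the lines of a generalized quadrangle. We first blow up the points by a polylogarithmic factor, a device also used in recent work on $R(3,t)$ by Campos–Jenssen–Michelen–Sahasrabudhe and Hefty–Horn–King–Pfender. We then put edges *inside* the blown-up points, which cancels the density loss in Behrend's construction.

The only results used without proof are standard probabilistic inequalities, the sunflower lemma, and basic facts about generalized quadrangles.

## 2. Soft codegree reduction

**Lemma 3.** *Let $Y$ be a random subset of a finite set $U$ that contains the elements independently, each with probability at most $1/2$. Let $\mathcal F$ be a finite multiset of nonempty subsets of $U$, and let $k(Y)$ count its members contained in $Y$. For every non-increasing $h:2^U\to[0,\infty)$,*
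$$\big(\mathbb E[e^{-k}h]\big)^2\le \mathbb E[\mathbf 1_{k=0}\,h^2].$$

*Proof.* We use induction on $|U|$. The case $U=\emptyset$ is trivial. Fix $u\in U$ and put $\theta=\mathbb P(u\in Y)$.

Suppose that $\{u\}\notin\mathcal F$. After conditioning on either $u\in Y$ or $u\notin Y$, the function $k$ counts members of a multiset of nonempty subsets of $U\setminus\{u\}$. Apply induction in both cases and use convexity of the square.

Suppose that $\{u\}\in\mathcal F$. Put $k'=k(Y\setminus\{u\})$ and $h'=h(Y\setminus\{u\})$. If $u\in Y$, then $k\ge k'+1$ and $h\le h'$. Hence
$$\mathbb E[e^{-k}h]\le(1-\theta+\theta/e)\,\mathbb E[e^{-k'}h'],\qquad \mathbb E[\mathbf 1_{k=0}h^2]=(1-\theta)\,\mathbb E[\mathbf 1_{k'=0}h'^2].$$
For $\theta\le1/2$ we have $(1-\theta+\theta/e)^2\le(1-0.6\theta)^2\le1-\theta$, so induction finishes the proof. ∎

Call a $3$-graph on $V$ *split* if for every vertex $v$ there are sets $U_1,U_2\subseteq V\setminus\{v\}$ such that:

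- **(S1)** every edge containing $v$ meets $U_1\cup U_2$;
- **(S2)** every edge avoiding $v$ has at most one vertex in $U_1$ and at most one in $U_2$.

No bound on codegrees is assumed.

**Proposition 4.** *For sufficiently large $\Delta$, every split $3$-graph $H$ with $n$ vertices and maximum degree at most $\Delta$ satisfies $\alpha(H)\ge \frac n{800}\sqrt{(\log\Delta)/\Delta}$.*

*Proof.* Put
$$p=\frac1{800}\sqrt{\frac{\log\Delta}{\Delta}},\qquad \delta=1600p,\qquad K=\frac{\log\Delta}{20}=20\delta\Delta p.$$
Suppose that $\alpha(H)<pn$. In particular, $pn>1$. For $I\subseteq V$ define
$$k_v(I)=|\{e\in H: v\in e,\ e\setminus\{v\}\subseteq I\}|,\qquad s_v(I)=\sum_{x\in I\setminus\{v\}}\operatorname{codeg}(vx).$$
Both functions are non-decreasing in $I$. Choose a random pair $(I,A)$, with $I$ independent and $A\subseteq V$ arbitrary, with probability proportional to the weight
$$\exp\Big(-\delta\sum_{a\in A}k_a(I)\Big).$$
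Let $\Omega_v$ be the event that $v\notin I\cup A$.

**Step 1: a local inequality.** We claim that for every $v$,
$$\mathbb P(v\in I)\ge\big(\mathbb E[\mathbf 1_{\Omega_v}e^{-k_v-\delta s_v}]\big)^4. \tag{1}$$

Take $U_1,U_2$ as in the definition of split. Write $k_v=k^{(1)}+k^{(2)}$, where $k^{(1)}$ counts the contributing edges that meet $U_1$. By (S1), the edges counted by $k^{(2)}$ meet $U_2$.

The weight of $(I,A)$, including the requirement that $I$ be independent, is the product over $e\in H$ of
$$\psi_e=\mathbf 1_{e\not\subseteq I}\,\exp\big(-\delta\,|\{a\in e\cap A:\ e\setminus\{a\}\subseteq I\}|\big).$$
Fix $i\in\{1,2\}$. Condition on values of $A$ and $I\setminus U_i$ that have positive probability and for which $\Omega_v$ holds. If $v\in e$, then $\psi_e=1$. If $v\notin e$, then by (S2) the factor $\psi_e$ depends on at most one vertex of $U_i$, and it is non-increasing in $I$. So the vertices of $U_i$ belong to $I$ independently, each with probability at most $1/2$.

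Under this conditioning, $k^{(i)}$ has the form required in Lemma 3. Apply that lemma and average over the conditioning using Jensen's inequality. For every non-increasing $h:2^V\to[0,1]$, since $h^2\le h$, we obtain
$$\big(\mathbb E[\mathbf 1_{\Omega_v}e^{-k^{(i)}}h]\big)^2\le\mathbb E[\mathbf 1_{\Omega_v}\mathbf 1_{k^{(i)}=0}\,h].$$
Use this first with $i=1$ and $h=e^{-k^{(2)}-\delta s_v}$, and then with $i=2$ and $h=\mathbf 1_{k^{(1)}=0}\,e^{-\delta s_v}$. This gives
$$\big(\mathbb E[\mathbf 1_{\Omega_v}e^{-k_v-\delta s_v}]\big)^4\le\mathbb E[\mathbf 1_{\Omega_v}\mathbf 1_{k_v=0}\,e^{-\delta s_v}].$$
If $\Omega_v$ holds and $k_v(I)=0$, then $I\cup\{v\}$ is independent. On such pairs the map $(I,A)\mapsto(I\cup\{v\},A)$ is injective, and it multiplies the weight by at least $e^{-\delta s_v(I)}$. So the right side is at most $\mathbb P(v\in I)$, which proves (1).

**Step 2: averaging.** The marginal probability of an independent set $I$ is proportional to
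$$w(I)=\prod_{v\in V}\frac{1+e^{-\delta k_v(I)}}2.$$
Since $w(\emptyset)=1$, this probability is at most $w(I)$.

Call $I$ *bad* if $k_v(I)>K$ for at least $n/10$ vertices $v$. We have $\delta K\le1$ for large $\Delta$, and $(1+e^{-x})/2\le e^{-x/4}$ for $x\in[0,1]$. So a bad set satisfies
$$w(I)\le e^{-\delta Kn/40}=\Delta^{-2pn}.$$
There are at most $\sum_{j\le pn}\binom nj\le(e/p)^{pn}\le\Delta^{pn}$ independent sets. Hence $\mathbb P(I\text{ is bad})\le\Delta^{-pn}\le1/\Delta$.

Every independent set has $|I|\le pn\le n/10$ and $\sum_v s_v(I)\le2\Delta pn$. The second bound shows that at most $n/10$ vertices have $\delta s_v(I)>K$. Thus, if $I$ is not bad, at least $7n/10$ vertices satisfy
$$v\notin I,\qquad k_v(I)\le K,\qquad \delta s_v(I)\le K.$$
Also $\mathbb P(v\notin A\mid I)=1/(1+e^{-\delta k_v(I)})\ge1/2$. Therefore
$$\frac1n\sum_v\mathbb E[\mathbf 1_{\Omega_v}e^{-k_v-\delta s_v}]\ge\Big(1-\frac1\Delta\Big)\frac7{20}\,e^{-2K}\ge\frac14\Delta^{-1/10}.$$
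By (1) and convexity, $p\ge\mathbb E|I|/n\ge4^{-4}\Delta^{-2/5}$. This is false for large $\Delta$. ∎

## 3. Proof of Theorem 2

**Lemma 5.** *Let $|V|=n$, $0<\rho\le1$ and $d>0$. Let $\mathcal T$ be a $3$-graph on $V$ with at most $dn$ edges. Let $\mathcal O$ be a family of nonempty subsets of $V$ with $\sum_{O\in\mathcal O}\rho^{|O|}\le\rho n/4$. Then there is a set $W$ with $|W|\ge\rho n/4$ that contains no member of $\mathcal O$ and for which $\mathcal T[W]$ has maximum degree at most $24\rho^2d$.*

*Proof.* Keep each vertex independently with probability $\rho$, and delete a vertex from each surviving member of $\mathcal O$. The resulting set $W_1$ satisfies
$$\mathbb E\Big[|W_1|-\frac{|\mathcal T[W_1]|}{4\rho^2d}\Big]\ge\rho n-\frac{\rho n}4-\frac{\rho n}4.$$
So in some outcome $|W_1|\ge\rho n/2$ and $\mathcal T[W_1]$ has average degree at most $12\rho^2d$. Delete the vertices of degree greater than $24\rho^2d$. At least half of $W_1$ remains. ∎

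*Proof of Theorem 2.* Sampling with probability $(2d)^{-1/2}$ and deleting a vertex from each edge gives $\alpha\ge n/\sqrt{8d}$. So we may assume that $d$ is large. After discarding at most half of the vertices, we may also assume that our $3$-graph $H$ has maximum degree at most $\Delta=6d$.

Call a pair *heavy* if its codegree in $H$ is at least $4$, and *light* otherwise. Let $\mathcal O$ consist of the following sets.

1. Pairs of codegree greater than $\Delta^{2/3}$. There are at most $n\Delta^{1/3}$ of these.
2. Unions of two distinct edges sharing a light pair. There are at most $2n\Delta$ of these.
3. Sets of five vertices $v,x,x',y,y'$ such that $vxx'$, $xx'y$ and $vyy'$ are edges, $vy$ is light, and $\operatorname{codeg}(xx')\le\Delta^{2/3}$. Choosing the three edges in this order shows that there are at most $3n\Delta^{5/3}$ of these.

For $\rho=\Delta^{-4/9}$ we have
$$\sum_{O\in\mathcal O}\rho^{|O|}\le\rho n\big(\Delta^{-1/9}+2\Delta^{-1/3}+3\Delta^{-1/9}\big)\le\rho n/4.$$
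Lemma 5 gives a set $W$ of size at least $\rho n/4$, containing no member of $\mathcal O$, such that $H[W]$ has maximum degree at most $\Delta'=24\rho^2\Delta=24\Delta^{1/9}$.

We show that $H[W]$ is split. Fix $v\in W$ and let $U_1=\{x\in W: vx\text{ is heavy}\}$. Since $W$ contains no set of type 2, the edges of $H[W]$ through $v$ that miss $U_1$ pairwise meet only in $v$. Form $U_2$ by choosing one vertex other than $v$ from each of these edges. Then (S1) holds. To check (S2), let $xyz$ be an edge of $H[W]$ avoiding $v$.

Suppose that $x,y\in U_1$. In $H$, choose an edge $vxa$ with $a\notin\{y,z\}$, and then an edge $vyb$ with $b\notin\{x,z,a\}$. These form a triangle with $xyz$, a contradiction.

Suppose that $x,y\in U_2$, chosen from the edges $vxx'$ and $vyy'$. These edges form a triangle with $xyz$ unless $z\in\{x',y'\}$. By symmetry assume that $z=x'$. Then either $xx'$ is of type 1 or $\{v,x,x',y,y'\}$ is of type 3. Both sets lie in $W$, a contradiction.

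Proposition 4 now gives
$$\alpha(H)\ge\frac{\rho n}{3200}\sqrt{\frac{\log\Delta'}{24\rho^2\Delta}}=\Omega\Big(n\sqrt{\frac{\log d}{d}}\Big).\qquad∎$$

## 4. The upper bound on the Ramsey number

From now on, constants may depend on $r$. We show that every triangle-free $r$-graph on $n$ vertices has $\alpha=\Omega(n^{2/3}(\log n)^{1/3})$.

### 4.1 Reducing the codegrees of triples

A *sunflower* is a family of sets whose pairwise intersections all equal one set, its *kernel*. The Erdős–Rado sunflower lemma states that any family of more than $s!(k-1)^s$ sets of size $s$ contains a sunflower with $k$ members.

Put $M=r\cdot r!\,(2r)^r$. Call a hypergraph *reduced* if it is triangle-free, its edges have sizes between $3$ and $r$, and each triple lies in at most $M$ edges. Induced subhypergraphs of a reduced hypergraph are reduced.

**Lemma 6.** *For every triangle-free $r$-graph $H$ there is a reduced hypergraph $H'$ on the same vertex set with $\alpha(H')\le\alpha(H)$.*

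*Proof.* Suppose that some triple lies in more than $M$ edges. Then $2r+1$ of those edges form a sunflower, whose kernel $S$ has size at least $3$. Replace them by the single edge $S$. This creates no new independent set.

It also creates no triangle. Indeed, suppose that $S,f,f'$ were a triangle. Some member $e$ of the sunflower has $e\setminus S$ disjoint from $f\cup f'$, and then $e,f,f'$ was already a triangle.

Each replacement decreases the number of edges, so repeating it ends in a reduced hypergraph. ∎

### 4.2 Counting edges

Let $H$ be reduced, with $n$ vertices and independence number $\alpha$. Put $L=2rM$. In this section a pair is *heavy* if its codegree exceeds $L$, and *light* otherwise. Given a heavy pair and at most $2r$ other vertices, some edge contains the pair and avoids those vertices.

**Fact A.** *If $ux$ and $uy$ are distinct heavy pairs, then every edge containing $x$ and $y$ contains $u$.*

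To see this, suppose that an edge $f$ contains $x,y$ but not $u$. Choose an edge $e\supseteq\{u,x\}$ avoiding $f\setminus\{x\}$. Then choose an edge $e'\supseteq\{u,y\}$ avoiding $(e\cup f)\setminus\{u,y\}$. The edges $e,e',f$ form a triangle, a contradiction.

In the situation of Fact A, the pair $xy$ has codegree at most $M$. So the heavy pairs form a triangle-free graph. In particular, every edge contains a light pair, and
$$|H|\le Ln^2. \tag{2}$$

**Fact B.** *Let $\mathcal E$ be a family of edges through a vertex $a$. Suppose that each $e\in\mathcal E$ has a marked vertex $b(e)\ne a$ forming a light pair with $a$. Then there is $\mathcal E'\subseteq\mathcal E$ with distinct marked vertices such that $Z=\{b(e):e\in\mathcal E'\}$ has the following properties:*

- *$|Z|\ge|\mathcal E|/(rL)$;*
- *if an edge $f\subseteq Z$ contains $b(e)$ and $b(e')$ for distinct $e,e'\in\mathcal E'$, then $e\cap e'$ contains a vertex $u$ with $au$ heavy.*

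To prove this, say that two members of $\mathcal E$ conflict if they share a vertex that forms a light pair with $a$. Each member conflicts with at most $(r-1)L$ others. Greedily choose a conflict-free family $\mathcal E'$ of size at least $|\mathcal E|/(rL)$. Its marked vertices are distinct, and $e\cap Z=\{b(e)\}$ for all $e\in\mathcal E'$. If the required vertex $u$ did not exist, then $e\cap e'=\{a\}$, and $e,e',f$ would be a triangle.

Call an edge $e$ *ordinary* if it contains a light pair $ab$ such that, for every $u\in e\setminus\{a,b\}$ with $au$ heavy, $bu$ is also heavy.

**Lemma 7.**

1. *There are at most $rL\alpha n$ ordinary edges.*
2. *Every edge of size $3$ is ordinary. An edge of size $4$ is ordinary unless its heavy pairs form a perfect matching.*
3. *We have $\alpha\ge c_1n^{2/3}$ for some $c_1=c_1(r)>0$.*
4. *Only $O(\alpha n^{5/4})$ edges of size $4$ contain no pair of codegree greater than $n^{3/4}$.*

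*Proof.* (1) Choose a witnessing ordered pair $(a,b)$ for each ordinary edge. Fix $a$, and apply Fact B to the edges whose witness starts with $a$, marking $b$.

Suppose that $Z$ contains an edge $f$. Take distinct $b(e),b(e')\in f$, and take $u$ as in Fact B. Both $ub(e)$ and $ub(e')$ are heavy, so $u\in f$ by Fact A. This is impossible, since $au$ is heavy and every vertex of $Z$ forms a light pair with $a$. Hence $|Z|\le\alpha$, and at most $rL\alpha$ edges were assigned to $a$.

(2) Consider the triangle-free graph of heavy pairs inside the edge. If it has an isolated vertex, take that vertex as $a$, with any $b$. If it is a path or a star, take a leaf $a$ and a vertex $b$ at distance two from it. If it is a $4$-cycle, take two opposite vertices. The only remaining case is a perfect matching on four vertices.

(3) Keep each vertex with probability $\varepsilon n^{-1/3}$, where $\varepsilon=(2L)^{-1/3}$, and delete a vertex from each surviving edge. Parts 1 and 2 bound the number of edges of size $3$, and inequality (2) bounds the rest. We get
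$$\alpha\ge\varepsilon n^{2/3}-\varepsilon^3rL\alpha-\varepsilon^4Ln^{2/3}=\tfrac{\varepsilon}2n^{2/3}-\tfrac r2\alpha .$$

(4) By part 1 it suffices to count the non-ordinary edges in question. Apply Fact B to those through a fixed vertex $a$, marking any vertex that forms a light pair with $a$.

By part 2, each such edge contains exactly one vertex $u$ with $au$ heavy. Partition $Z$ into classes $Z_u$ accordingly. Each class has size at most $n^{3/4}$. By Fact B, every edge inside $Z$ lies inside one class. Applying part 3 to each $H[Z_u]$ gives
$$\alpha\ge\sum_u c_1|Z_u|^{2/3}\ge c_1|Z|\,n^{-1/4}.$$
So $O(\alpha n^{1/4})$ of these edges pass through $a$. Summing over $a$ proves the claim. ∎

### 4.3 Completing the bound

By Lemma 6 it suffices to treat a reduced hypergraph $H$. We may assume that $n$ is large and that $\alpha\le n^{2/3}\log n$. Let $\mathcal O$ consist of:

- the pairs of codegree greater than $n^{3/4}$, of which there are $O(n^{5/4})$ by (2);
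- the edges of size $4$ containing no such pair, of which there are $O(n^{23/12}\log n)$ by Lemma 7;
- the edges of size at least $5$, of which there are $O(n^2)$ by (2).

For $\rho=n^{-5/16}$,
$$\frac1{\rho n}\sum_{O\in\mathcal O}\rho^{|O|}=O\big(n^{-1/16}+n^{-1/48}\log n+n^{-1/4}\big)=o(1).$$
Apply Lemma 5, taking $\mathcal T$ to be the at most $rL\alpha n$ edges of size $3$. We obtain a set $W$ with $|W|\ge\rho n/4$ such that $H[W]$ is a triangle-free $3$-graph of maximum degree at most $d=24rL\rho^2\alpha$.

By Lemma 7(3), $d=\Omega(n^{1/24})$. Theorem 2 therefore gives
$$\alpha=\Omega\Big(\rho n\sqrt{\frac{\log n}{\rho^2\alpha}}\Big).$$
Thus $\alpha^{3}=\Omega(n^2\log n)$, as required. ∎

## 5. The matching construction

### 5.1 Labels

Put $D=18r$, and let $m$ be a large integer. Define
$$g=rDm^2,\qquad B=(\mathbb Z/rm\mathbb Z)^D,\qquad G=\mathbb Z/g\mathbb Z,\qquad \Gamma=B\times G,\qquad X=\Gamma\times\Gamma.$$
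Let
$$S=\{(a,\|a\|_2^2):a\in\{1,\dots,m\}^D\}\subseteq\Gamma,\qquad T=S\times S\subseteq X.$$
Then $|T|=m^{2D}$ and $|X|=\Theta(m^{2D+4})$.

Call $w,w'\in X$ *separated* if, in at least one of the two $\Gamma$-coordinates, $w-w'$ has zero $B$-component and nonzero $G$-component.

**Lemma 8.** *Let $\sigma,\sigma',\sigma''\in T$.*

1. *If $1\le i<j<k\le r$ and $(j-i)\sigma+(k-j)\sigma'=(k-i)\sigma''$, then $\sigma=\sigma'=\sigma''$.*
2. *If $w-w'=h(\sigma-\sigma')$ for an integer $h$ with $1\le|h|<r$, then $w$ and $w'$ are not separated.*

*Proof.* Consider either $\Gamma$-coordinate, and let $a,a',a''$ be the corresponding integer vectors.

In part 1, the moduli are large enough that the equation holds over the integers. So $a''$ is a proper convex combination of $a$ and $a'$, and $\|a''\|^2$ is the same combination of $\|a\|^2$ and $\|a'\|^2$. Strict convexity gives $a=a'=a''$.

In part 2, if $h(a-a')\equiv0\pmod{rm}$, then $a=a'$. So the $G$-component vanishes whenever the $B$-component does. ∎

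### 5.2 A hypergraph on the labels

The set $T$ has density $\Theta(g^{-2})$ in $X$. The next lemma recovers exactly this factor.

**Lemma 9.** *For large $m$ there is a triangle-free $r$-graph $J$ on $X$ such that any two vertices in a common edge are separated and $\alpha(J)\le r^2|X|/g^2$.*

*Proof.* We first build an $r$-graph $J_0$ on $G\times\Gamma$, a set of size $n_0=\Theta(m^{D+4})$.

Call an $r$-set $\{(y_i,\gamma_i):i\in[r]\}$ *allowed* if the $y_i$ are distinct and the $B$-components of the $\gamma_i$ are distinct. Call a subset of $G\times\Gamma$ *large* if it has at least $|\Gamma|/g^2=n_0/g^3$ elements in each of some $r$ parts $\{y\}\times\Gamma$. The number of allowed sets in a large set is at least
$$(n_0/g^3-rg)^r\ge\tfrac12n_0^rg^{-3r}.$$

Choose each allowed set independently with probability $n_0^{4/3-r}$. The expected number of triangles is at most $n_0^{3r-3}n_0^{4-3r}=n_0$. The expected number of edges in a given large set is at least $\mu=\frac12n_0^{4/3}g^{-3r}$, and $\mu/n_0=\Theta(m^{4/3})\to\infty$.

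By Chernoff's bound, every large set contains at least $\mu/2$ edges, except with probability at most $2^{n_0}e^{-\mu/8}=o(1)$. By Markov's inequality, there are at most $2n_0$ triangles with probability at least $1/2$. Take an outcome with both properties and delete an edge from each triangle. The resulting $J_0$ is triangle-free, and every large set contains one of its edges.

For each $\beta\in B$, place two copies of $J_0$ in $X$:

- one on the *row slab* $(\{\beta\}\times G)\times\Gamma$, using the map $(y,\gamma)\mapsto((\beta,y),\gamma)$;
- one on the *column slab* $\Gamma\times(\{\beta\}\times G)$, using the map $(y,\gamma)\mapsto(\gamma,(\beta,y))$.

Let $J$ be the union of all these copies. Any two vertices in an edge of $J$ are separated.

Suppose that $J$ has a triangle. Two of its edges are of the same kind, say row edges. They intersect, so they lie in the same row slab. The third edge has two corners in that slab. A column edge meets each row slab at most once, so the third edge is a row edge of the same slab. This contradicts the choice of $J_0$.

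Finally, let $W$ be independent in $J$. Call a row $\{\gamma\}\times\Gamma$ or a column $\Gamma\times\{\gamma\}$ *rich* if it contains at least $|\Gamma|/g^2$ elements of $W$. Each row slab has at most $r-1$ rich rows, and each column slab has at most $r-1$ rich columns. Therefore
$$|W|\le(r-1)^2|B|^2+2|\Gamma|^2/g^2=\big((r-1)^2+2\big)|X|/g^2\le r^2|X|/g^2.\qquad∎$$

### 5.3 The random hypergraph

For every prime power $q$ there is a generalized quadrangle of order $(q,q)$; see [PT]. We use the following standard properties.

- It has $N=(q+1)(q^2+1)$ points and $N$ lines. Each line has $q+1$ points, and each point is on $q+1$ lines.
- Two points lie on at most one line, and any three pairwise collinear points lie on a common line.
- Its collinearity graph has nontrivial eigenvalues $q-1$ and $-q-1$. Consequently, its incidence matrix has second singular value $\sqrt{2q}$.

Let $\mathcal P$ be its point set. We define an $r$-graph $H$ on $\mathcal P\times[g^2]\times X$, so the number of vertices is $n=Ng^2|X|$. The vertex $(x,i,w)$ lies *over* the point $x$. Each set $\{x\}\times\{i\}\times X$ is a *sheet*. Put a copy of $J$ on every sheet, and call these edges *sheet edges*.

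For each line $\ell$, add *line edges* as follows. All random choices are uniform and independent, and they are made afresh for each line.

1. Give every point of $\ell$ a random *type* in $[r]$. The vertices over a point inherit its type.
2. Give every sheet over a point of $\ell$ a random shift $\xi\in X$. The vertex $(x,i,w)$ of that sheet receives the *label* $w+\xi$.
3. For $(z,\sigma)\in X\times T$ and $j\in[r]$, let $V_j(z,\sigma)$ be the set of vertices over $\ell$ with type $j$ and label $z+j\sigma$. If $V_r(z,\sigma)\neq\emptyset$, choose a random *apex* $v\in V_r(z,\sigma)$. Add all edges $\{v_1,\dots,v_{r-1},v\}$ with $v_j\in V_j(z,\sigma)$ for each $j<r$.

The vertices of a line edge have distinct types, so they lie over distinct points.

**Lemma 10.** *In every outcome, $H$ is triangle-free.*

*Proof.* Suppose that there is a triangle, and consider the points under its corners.

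*All three corners lie over one point.* Then all three edges are sheet edges, and they lie in one sheet. This contradicts Lemma 9.

*Two corners lie over $x$ and the third lies over $y\ne x$.* The first two corners lie in a sheet edge, so they are in the same sheet and their $X$-coordinates $w,w'$ are separated. The other two edges are line edges of the unique line through $x$ and $y$.

On that line, let $x$ and $y$ have types $i\ne j$, let the sheet have shift $\xi$, and let the third corner have label $\lambda$. For some $\sigma,\sigma'\in T$,
$$\lambda-(w+\xi)=(j-i)\sigma,\qquad\lambda-(w'+\xi)=(j-i)\sigma'.$$
Subtracting these equations contradicts Lemma 8(2).

*The corners lie over three distinct points.* These points are pairwise collinear, so they lie on one line $\ell$, and all three edges are line edges of $\ell$. The corners have distinct types $i<j<k$.

Let $(z,\sigma)$, $(z',\sigma')$ and $(z'',\sigma'')$ be the parameters of the edges joining the corners of types $ij$, $jk$ and $ik$, respectively. Comparing labels gives
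$$(j-i)\sigma+(k-j)\sigma'=(k-i)\sigma''.$$
By Lemma 8(1), $\sigma=\sigma'=\sigma''$, and hence $z=z'=z''$. All three edges therefore contain the same apex. But the edges of a triangle have no common vertex. ∎

### 5.4 The independence number

Put $\Lambda=16r^3$ and $t=\Lambda(q^2+1)|X|$.

**Lemma 11.** *There is $\eta=\eta(r)>0$ such that, if $|X||T|\le q$, then every fixed set $I$ of $t$ vertices is independent in $H$ with probability at most $\exp(-\eta\,t\,m^{2D-4})$.*

*Proof.* We may assume that $I$ contains no sheet edge. Let $a_x|X|$ be the number of vertices of $I$ over the point $x$. There are $g^2$ sheets over $x$, so Lemma 9 gives $0\le a_x\le r^2$. Also $\sum_xa_x=\Lambda(q^2+1)$.

The line sums $s_\ell=\sum_{x\in\ell}a_x$ have mean $\Lambda$. The singular value bound gives
$$\sum_\ell(s_\ell-\Lambda)^2\le2q\sum_xa_x^2\le2r^2\Lambda N.$$
So at most $8r^2N/\Lambda\le N/2$ lines have $s_\ell<\Lambda/2$.

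Fix a line $\ell$ with $s_\ell\ge\Lambda/2\ge r(1+r^2)$. Greedily choose disjoint sets $P_1,\dots,P_r\subseteq\ell$, each with total $a$-weight between $1$ and $1+r^2$.

Fix $(z,\sigma)\in X\times T$. For $x\in P_j$, consider the event that $x$ has type $j$ and some vertex of $I$ over $x$ has label $z+j\sigma$. The sheets have independent uniform shifts, so this event has probability at least
$$\frac{1-e^{-a_x}}r\ge\frac{a_x}{r(1+a_x)}\ge\frac{a_x}{2r^3}.$$
These events are independent for different points $x$. Hence $I$ meets all of $V_1(z,\sigma),\dots,V_r(z,\sigma)$ with probability at least
$$\kappa=\big(1-e^{-1/(2r^3)}\big)^r.$$
Let $Y$ count the pairs $(z,\sigma)$ for which $I$ meets all $r$ of these sets. Then $\mathbb EY\ge\kappa|X||T|$.

Each sheet has exactly one vertex with any given label, so $|V_r(z,\sigma)|\le(q+1)g^2$. Condition on the types and shifts. For each pair counted by $Y$, the apex lies in $I$ with probability at least $\theta=1/((q+1)g^2)$, independently of the other pairs. If any of these apexes lies in $I$, then $I$ contains an edge.

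Since $\theta Y\le\theta|X||T|\le1$, the probability that $I$ contains no line edge of $\ell$ is at most
$$\mathbb E\,e^{-\theta Y}\le1-\tfrac12\theta\,\mathbb EY\le\exp\big(-\tfrac12\theta\kappa|X||T|\big).$$
There are at least $N/2$ such lines, and their random choices are independent. Thus
$$\mathbb P(I\text{ is independent})\le\exp\Big(-\frac{\kappa(q^2+1)|X|\,m^{2D}}{4g^2}\Big)=\exp(-\eta\,t\,m^{2D-4}),$$
where $\eta=\kappa/(4\Lambda r^2D^2)$. ∎

*Completion of the proof of Theorem 1.* Let $q$ be a large power of $2$, and let $m$ be the least positive integer with $\eta m^{2D-4}\ge5\log q$. Then $m\to\infty$ as $q\to\infty$, while $g$, $|X|$ and $|T|$ are polylogarithmic in $q$. So Lemmas 9 and 11 apply, and $n\le q^4$.

The expected number of independent $t$-sets is at most $q^{4t}q^{-5t}<1$. By Lemma 10, some outcome is therefore a triangle-free $r$-graph with $\alpha<t$. Its parameters satisfy
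$$n=\Theta(q^3m^{2D+8}),\qquad t=\Theta(q^2m^{2D+4}),\qquad \frac{t^3}{n^2}=\Theta(m^{2D-4})=\Theta(\log n).$$
Hence $\alpha=O(n^{2/3}(\log n)^{1/3})$.

Doubling $q$ changes $n$ by a bounded factor, so taking induced subhypergraphs gives the same bound for every large $n$. Together with Section 4, this shows that the minimum independence number is $\Theta_r(n^{2/3}(\log n)^{1/3})$. Inverting this relation gives
$$R(C_3^r,K_t^r)=\Theta_r\big(t^{3/2}/\sqrt{\log t}\big).\qquad∎$$
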